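\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SM}{\mathit{SM}}
\newcommand{\LCS}{\mathit{LCS}}
\newcommand{\ED}{\mathit{ED}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\title{Synchronization at Constant Cost: Explicit Insertion-Deletion Codes over Optimal Alphabets and Beyond the Gilbert--Varshamov Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A code that corrects a $\delta$ fraction of insertions and deletions (an insdel code) has rate at most $1-\delta$. Haeupler and Shahrasbi approached this Singleton bound by attaching a synchronization string to an ordinary error correcting code. Over $q$ letters their method spends $\Theta(\log\log q)$ bits per symbol on synchronization, so it needs $2^{\Theta(\eps^{-1}\log(1/\eps))}$ letters to come within $\eps$ of the bound. No improvement of the string alone removes this overhead.

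We show that $O(1)$ bits per symbol suffice. For every $\delta\in(0,1)$ and every $q\ge C(1-\delta)^{-4}$, where $C$ is an absolute constant, we construct insdel codes of rate at least
\[
(1-\delta)\left(1-\frac{\frac74\log\frac1{1-\delta}+C}{\log q}\right)
\]
with deterministic polynomial-time encoding and decoding. This gives rate $1-\delta-\eps$ over $2^{O(1/\eps)}$ letters, which is optimal for every fixed $\delta$.

Further, once $\delta$ exceeds an absolute constant $\delta_0<1$, these explicit codes have higher rate than the Gilbert--Varshamov bound for insdel codes, for all such $q$. The main idea is to let the message synchronize itself: each decoded layer of the codeword serves as the index string for a larger layer.
\end{abstract}

\newpage
\section{Introduction}

This paper asks how much redundancy a code must spend on \emph{synchronization}, that is, on telling the receiver where each surviving symbol came from. The question belongs to coding theory, while the strings used to answer it belong to pattern avoidance. We review both sides before stating our results. Throughout, logarithms are binary, $\delta\in(0,1)$ is the fraction of errors, and $\eta=1-\delta$.

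\subsection{Motivation and Previous Work in Coding Theory}

A code of length $n$ that corrects $\delta n$ insertions and deletions has rate $R\le 1-\delta+o(1)$. For a code over $q$ letters, we call
\[
(1-\delta-R)\log q
\]
its \emph{gap}. This is the number of bits per symbol by which it misses the Singleton bound. For erasures, whose positions are known, algebraic geometry codes have a gap that tends to $0$ as $q$ grows \cite{TVZ}. The gap of an insdel code therefore measures the price of not knowing the positions.

Two bounds frame the problem. Haeupler, Shahrasbi and Sudan \cite{HSS} showed that for fixed $\delta$ the gap is bounded away from zero, so rate $1-\delta-\eps$ requires $2^{\Omega(1/\eps)}$ letters. In the other direction, Levenshtein \cite{Lev} proved the Gilbert--Varshamov (GV) bound for insdel codes. For $\delta\le1-1/q$ it gives codes of rate
\begin{equation}\label{eq:GV}
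R_{GV}=1+\delta-2H_q(\delta),
\end{equation}
where $H_q$ is the $q$-ary entropy function. Their gap tends to $2H_2(\delta)$ as $q$ grows. No efficient way to construct or decode them is known.

Efficient insdel codes go back to Schulman and Zuckerman \cite{SZ}, and Guruswami and Wang \cite{GW} extended them to high noise and to high rate. Haeupler and Shahrasbi \cite{HS} were the first to approach the Singleton bound. They attach a fixed index string over $W$ letters to a code for Hamming-type errors. The index costs $\eta\log W$ bits per symbol. In addition, every symbol that the index may misplace costs about $\log q$ bits. Any string over $W$ letters can misplace roughly a $1/W$ fraction of its symbols, because its most frequent letter can be shifted by one occurrence. Balancing the two costs gives a gap of $\Theta(\log\log q)$ for fixed $\delta$, and hence alphabet size $2^{\Theta(\eps^{-1}\log(1/\eps))}$. To our knowledge, no efficient construction with a smaller gap was known.

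Other regimes have been studied intensively. For a small fraction of errors see Cheng, Jin, Li and Wu \cite{CJLW} and Haeupler \cite{Hae}. For a constant number of deletions, En Gad \cite{EnGad} recently improved on the greedy bound by a polynomial factor. Bukh, Guruswami and H\aa stad \cite{BGH} correct more deletions than \eqref{eq:GV} allows over alphabets of size $O(1/\eta)$, at a very small positive rate.

\subsection{Motivation and Previous Work in Pattern Avoidance}

The index strings of \cite{HS} are $\eps$-synchronization strings, in which any two adjacent substrings are far apart in edit distance. Cheng, Haeupler, Li, Shahrasbi and Wu \cite{CHLSW} studied how small their alphabet can be, with the aim of lowering the redundancy of the resulting codes. They gave deterministic constructions over $O(\eps^{-2})$ letters. From the theorem of Bukh and Zhou \cite{BZ} on twins in words, they also derived a lower bound of $\Omega(\eps^{-3/2})$. They showed that four letters suffice for some $\eps<1$, and Xu, Fu, Qiao and Tao \cite{XFQT} have since reduced this to three.

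By the calculation above, progress on the strings alone changes only the constant in front of $\log\log q$. A bounded gap needs a different way of using them.

\subsection{Our Results}

We call a family of codes \emph{explicit} if, for fixed $\delta$ and $q$, it has a code of every sufficiently large length $n$, with deterministic encoding and decoding in time polynomial in $n$.

\subsubsection{Insdel Codes over Alphabets of Optimal Size}

Our main theorem bounds the gap independently of $q$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $\delta\in(0,1)$, $\eta=1-\delta$ and $q\ge C\eta^{-4}$. Then there is an explicit family of codes over $q$ letters that can be decoded from any $\delta n$ insertions and deletions and has gap at most
\[
\eta\left(\frac74\log\frac1\eta+C\right).
\]
\end{theorem}

This determines the alphabet size that efficient codes need in order to approach the Singleton bound.

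\begin{corollary}\label{cor:alphabet}
For every $\delta\in(0,1)$ and $0<\eps<1-\delta$, there is an explicit family of codes of rate at least $1-\delta-\eps$ over $2^{O(1/\eps)}$ letters that can be decoded from any $\delta n$ insertions and deletions. For fixed $\delta$, every family with this rate and error tolerance needs $2^{\Omega(1/\eps)}$ letters.
\end{corollary}

\subsubsection{Explicit Codes Beyond the Gilbert--Varshamov Bound}

For small $\eta$ and large $q$, every code has gap at least about $\eta\log(1/\eta)$, while the GV bound gives about $2\eta\log(1/\eta)$. The coefficient in Theorem~\ref{thm:main} lies strictly between the two. We obtain an insdel counterpart, at high noise, of the theorem of Tsfasman, Vl\u{a}du\c{t} and Zink \cite{TVZ}.

\begin{corollary}\label{cor:GV}
There is an absolute constant $\delta_0<1$ such that, for all $\delta\in(\delta_0,1)$ and all $q\ge C\eta^{-4}$, the codes of Theorem~\ref{thm:main} have rate strictly greater than $R_{GV}$.
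\end{corollary}

We know of no earlier codes, explicit or not, that beat \eqref{eq:GV} at a fixed $\delta$ for all large $q$. We do not determine the optimal gap exactly. Our $\delta_0$ is close to $1$, and our bound on the gap does not tend to $0$ with $\delta$.

\subsubsection{Index Strings That Carry Information}

An index string must be known when it is used, but it need not be known in advance. We split each symbol into layers of increasing width. Layer $0$ is a fixed string whose alphabet depends only on $\eta$. It aligns the received word crudely, which is affordable for a narrow layer of data. Once a data layer of $w$ bits has been decoded, it is a known string over $2^w$ letters. If it looks random, it aligns the received word up to a $2^{-\Omega(w)}$ fraction of errors, which is affordable for a wider layer. The losses form a convergent series, so only layer $0$ is paid for in full.

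Several ingredients come from earlier work. Indexing by repeated longest common subsequences is due to \cite{HS}. We add a halving argument that makes its error nearly linear in the quality of the string, where it was a square root. The use of small-bias spaces to destroy self-matchings follows \cite{CJLW,Hae}. The permutations behind layer $0$ are a finite-field, partly random variant of those of Beame, Blais and Huynh-Ngoc \cite{BBH}.

\paragraph{Organization.} Section~\ref{sec:base} constructs layer $0$, and Section~\ref{sec:codes} proves Theorem~\ref{thm:main}. Section~\ref{sec:lower} proves the corollaries.

\section{Some Notations and Definitions}

We write $\LCS(S,S')$ for the length of a longest common subsequence of two strings. Their edit distance, the least number of insertions and deletions that turns one into the other, is
\[
\ED(S,S')=|S|+|S'|-2\LCS(S,S').
\]
A \emph{permutation} of an alphabet is a string containing each letter once. Constants in $O(\cdot)$ are absolute unless stated otherwise.

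\begin{definition}[Half-errors]
An erasure counts as one half-error, and a wrong symbol counts as two. A code that corrects $t$ half-errors has Hamming distance at least $t+1$.
\end{definition}

\begin{definition}[$\theta$-synchronization string \cite{HS}]
A string $U$ is a $\theta$-synchronization string if $\LCS(U[i,j),U[j,k))<\frac\theta2(k-i)$ for all $1\le i<j<k\le|U|+1$.
\end{definition}

Decoding needs only the following weaker property, which is essentially the self-matching property of \cite{HS}.

\begin{definition}[$\eps$-index string]
A \emph{self-matching} of $S$ is a sequence of pairs $(a_1,b_1),\dots,(a_k,b_k)$ with $a_1<\dots<a_k$ and $b_1<\dots<b_k$, such that $a_i\ne b_i$ and $S[a_i]=S[b_i]$ for all $i$. Let $\SM(S)$ be the largest possible $k$. We call $S$ an \emph{$\eps$-index string} if $\SM(S)\le\eps|S|$.
\end{definition}

The usual dynamic program for $\LCS(S,S)$, with matches on the diagonal forbidden, computes $\SM(S)$.

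\begin{definition}[Chain]
A \emph{chain} in $[N]^2$ is a sequence of distinct pairs that is nondecreasing in both coordinates.
\end{definition}

A chain has fewer than $2N$ pairs. If a string is cut into $N$ consecutive blocks, then the pairs of blocks joined by a self-matching form a chain.

\section{$\eps$-Index Strings with Alphabet Size $O(\eps^{-12/7})$}\label{sec:base}

In this section we construct layer $0$. The strings of \cite{CHLSW} would already suffice for Corollary~\ref{cor:alphabet}, but Corollary~\ref{cor:GV} needs an exponent below $2$. We use their strings to schedule a sequence of permutations.

\begin{theorem}[Theorem 1.2 of \cite{CHLSW}]\label{thm:CHLSW}
There is a constant $c_0$ such that, for every fixed $\theta\in(0,1)$, a $\theta$-synchronization string of length $N$ over at most $c_0\theta^{-2}$ letters can be constructed deterministically in time polynomial in $N$.
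\end{theorem}

\begin{lemma}\label{lem:chain}
Let $U$ be a $\theta$-synchronization string of length $N$. A chain in which every pair $(a,b)$ has $a\ne b$ and $U[a]=U[b]$ contains at most $4\theta N$ pairs.
\end{lemma}

\begin{proof}
We first show that $\SM(U)\le2\theta N$ (compare \cite[Theorem 6.4]{HS}). Consider the pairs of a self-matching that have $a<b$. Group the first such pair $(a,b)$ with all later ones whose first entry is less than $b$, and let $b^*$ be the largest second entry in this group. The group is a common subsequence of $U[a,b)$ and $U[b,b^*]$, so its size is less than $\theta/2$ times their total length. Repeat with the remaining pairs. The intervals $[a,b)$ of different groups are disjoint, and so are the intervals $[b,b^*]$. Hence at most $\theta N$ pairs have $a<b$, and symmetrically at most $\theta N$ have $a>b$.

Next, if $a<b$ and $U[a]=U[b]$, then $1\le\LCS(U[a,b),U[b,b+1))<\frac\theta2(b+1-a)$, so $b-a\ge1/\theta$. Whenever a step of the chain keeps one coordinate fixed, it therefore moves the other by at least $1/\theta$. There are at most $2\theta N$ such steps. Removing the pairs reached by these steps leaves a self-matching.
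\end{proof}

\begin{lemma}\label{lem:perm}
For every sufficiently large prime $p$, there are permutations $\pi_{t,j}$ of an alphabet of $p^3$ letters, indexed by $t\in\F_p$ and $j\in[p^4]$, such that
\begin{enumerate}
\item[(a)] $\LCS(\pi_{t,j},\pi_{t',j'})=O(p^{5/4})$ whenever $t\ne t'$;
\item[(b)] $\LCS(\pi_{t,j},\pi_{t,j'})=O(p^{7/4})$ whenever $j\ne j'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The letters are the polynomials $f$ of degree at most $2$ over $\F_p$. We represent field elements by $0,\dots,p-1$ and put $D=\lceil\sqrt p\,\rceil$. For each $t$, divide the letters into $p$ \emph{slabs} according to $f(t)$. Divide each slab into at most $D$ \emph{groups} according to $\lfloor f'(t)/D\rfloor$, where $f'$ is the derivative. A group has at most $Dp$ letters.

The permutation $\pi_{t,j}$ lists the slabs in uniformly random order. Within a slab it lists the groups in increasing order of $\lfloor f'(t)/D\rfloor$. Within a group it lists the letters in uniformly random order. All these random choices are independent.

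For $t\ne t'$, a \emph{cell} is the intersection of a $t$-slab and a $t'$-slab, and a \emph{piece} is the intersection of a $t$-group and a $t'$-group. The letters of a cell have the form $f_0+\alpha(x-t)(x-t')$ with $\alpha\in\F_p$, so they have distinct values of $f'(t)$. Thus a piece has at most $D$ letters. Moreover, every letter satisfies
\begin{equation}\label{eq:reverse}
f'(t)+f'(t')=2\,\frac{f(t)-f(t')}{t-t'},
\end{equation}
and the right-hand side is constant on a cell.

Two independent uniform orders on a set of size at most $m$ have a common subsequence of length $k=\lceil4\sqrt m\,\rceil$ with probability at most
\[
\binom mk\frac1{k!}\le\left(\frac{e^2m}{k^2}\right)^k\le2^{-k}.
\]
For every two of our permutations, apply this to the slab orders ($m=p$) and to each group ($m=Dp$) when $t=t'$, and to each piece ($m=D$) when $t\ne t'$. There are polynomially many events in $p$, each of probability at most $2^{-4p^{1/4}}$. Fix an outcome in which none of them occurs.

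For (b), a common subsequence visits at most $4\sqrt p$ slabs and at most $D$ groups in each slab. It takes at most $4\sqrt{Dp}$ letters from each group. The product of these bounds is $O(p^{7/4})$.

For (a), fix a common subsequence. The ranks of its slabs in the two permutations are nondecreasing, so it visits fewer than $2p$ cells. Within one cell, let $u,u'\in\{0,\dots,p-1\}$ represent $f'(t)$ and $f'(t')$. By \eqref{eq:reverse}, the integer $u+u'$ takes at most two values. Consider the letters of the subsequence that lie in this cell and have a given value of $u+u'$. Along them, both $\lfloor u/D\rfloor$ and $\lfloor u'/D\rfloor$ are nondecreasing. One of the two is constant, since otherwise the last letter would exceed the first in both $u$ and $u'$. Then $u$ and $u'$ are each confined to $D$ consecutive integers, so these letters lie in at most two pieces.

The subsequence thus meets at most four pieces per cell and takes at most $4\sqrt D$ letters from each piece. Its length is at most $32p\sqrt D=O(p^{5/4})$.
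\end{proof}

\begin{theorem}\label{thm:base}
For every fixed $\eps\in(0,1)$ and all sufficiently large $n$, an $\eps$-index string of length $n$ over $O(\eps^{-12/7})$ letters can be constructed deterministically in time polynomial in $n$.
\end{theorem}

\begin{proof}
Let $p$ be a large prime depending only on $\eps$, and find the permutations of Lemma~\ref{lem:perm} by exhaustive search. Put $N=\lceil n/p^3\rceil$. By Theorem~\ref{thm:CHLSW}, we can construct a $\theta_1$-synchronization string $T\in\F_p^N$ and a $\theta_2$-synchronization string $J\in[p^4]^N$, with $\theta_1=O(p^{-1/2})$ and $\theta_2=O(p^{-2})$. Let
\[
S=\pi_{T[1],J[1]}\circ\pi_{T[2],J[2]}\circ\dots\circ\pi_{T[N],J[N]}.
\]
A self-matching of $S$ joins a chain of pairs of blocks $(a,b)$. None has $a=b$, because a block repeats no letter. We bound the contributions of three kinds of pairs, using Lemmas~\ref{lem:chain} and~\ref{lem:perm}.
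\begin{itemize}
\item Fewer than $2N$ pairs have $T[a]\ne T[b]$. Each contributes $O(p^{5/4})$.
\item At most $4\theta_1N$ pairs have $T[a]=T[b]$ and $J[a]\ne J[b]$. Each contributes $O(p^{7/4})$.
\item At most $4\theta_2N$ pairs have $J[a]=J[b]$. Each contributes at most $p^3$.
\end{itemize}
Hence $\SM(S)=O(p^{5/4}N)=O(p^{-7/4}n)$ for $n\ge p^3$. By Bertrand's postulate we can choose $p=O(\eps^{-4/7})$ so that this is at most $\eps n$. The first $n$ symbols of $S$ form the required string, over $p^3=O(\eps^{-12/7})$ letters.
\end{proof}

\section{Deterministic Constructions of Insdel Codes with Bounded Gap}\label{sec:codes}

We first show how to align a received word using a known index string. We then turn an arbitrary string into an index string, and recall the codes used in each layer. Section~\ref{sec:layers} combines these three tools.

\subsection{Indexing with Few Extra Half-Errors}

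For $\eps\in(0,1)$, put
\[
\varphi(\eps)=\eps\left(2\log\frac1\eps+5\right).
\]

\begin{lemma}\label{lem:index}
Let $S$ be an $\eps$-index string of length $n$, and let $X$ be any string of length $n$. Let $(S,X)$ be the string of pairs $(S[a],X[a])$, and suppose that $\ED(Y,(S,X))\le\delta n$. Given $S$ and $Y$, one can compute in polynomial time a list of $\lceil\log(1/\eps)\rceil+1$ words of length $n$, possibly with erasures, one of which is within $(\delta+\varphi(\eps))n$ half-errors of $X$.
\end{lemma}

\begin{proof}
Run $K=\lceil\log(1/\eps)\rceil+1$ rounds. In each round, compute a longest common subsequence of $S$ and the first components of the unused symbols of $Y$. Assign each matched symbol of $Y$ to the position it is matched with, and mark it as used. After round $\rho$, form a word $Z_\rho$ as follows. If exactly one symbol has been assigned to position $a$ so far, then $Z_\rho[a]$ is its second component. Otherwise $Z_\rho[a]$ is an erasure. Output $Z_1,\dots,Z_K$.

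Fix $d$ deletions and $i$ insertions, with $d+i\le\delta n$, that turn $(S,X)$ into $Y$. Call the inserted symbols \emph{forged} and the other symbols of $Y$ \emph{genuine}. Let $u_\rho$ and $g_\rho$ be the numbers of forged and genuine symbols that are unused after round $\rho$. In particular $u_0=i$.

The first components of the unused genuine symbols always form a subsequence of $S$. So round $\rho$ uses at least $g_{\rho-1}$ symbols. It uses exactly $(g_{\rho-1}-g_\rho)+(u_{\rho-1}-u_\rho)$ symbols, and therefore
\begin{equation}\label{eq:halving}
g_\rho\le u_{\rho-1}-u_\rho .
\end{equation}
A genuine symbol is \emph{misplaced} if it is assigned to a position other than its own. The true and assigned positions of the symbols misplaced in one round form a self-matching of $S$. Hence at most $\rho\eps n$ symbols are misplaced in the first $\rho$ rounds.

Charge a position one unit if its own symbol has not been assigned to it, and one unit for every other symbol assigned to it. This charge is at least the number of half-errors at that position. The charges of the first kind total at most $d+g_\rho+\rho\eps n$, and those of the second kind at most $(i-u_\rho)+\rho\eps n$. By \eqref{eq:halving}, the number of half-errors in $Z_\rho$ is at most
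\[
\delta n+2K\eps n+(u_{\rho-1}-2u_\rho).
\]
If $u_{\rho-1}\le2u_\rho$ for some $\rho\le K$, then the last term is at most $0$ for that $\rho$. Otherwise $u_{K-1}\le2^{-(K-1)}n\le\eps n$, and the last term is at most $\eps n$ for $\rho=K$. Finally, $(2K+1)\eps\le\varphi(\eps)$.
\end{proof}

\subsection{Turning Any String into an Index String}

A multiset of binary vectors is \emph{$\gamma$-biased} if every nontrivial $\F_2$-linear character has average at most $\gamma$ in absolute value on it. By Fourier expansion, a random element then satisfies any $\ell$ linearly independent affine equations with probability at most $2^{-\ell}+\gamma$. A $\gamma$-biased multiset in $\F_2^m$ can be listed deterministically in time polynomial in $m/\gamma$ \cite{NN,AGHP}.

\begin{lemma}\label{lem:mask}
Fix an integer $w\ge12$. For all sufficiently large $n$, one can list in polynomial time a set $\mathcal R\subseteq(\F_2^w)^n$ with the following property. For every $c\in(\F_2^w)^n$ there is an $r\in\mathcal R$ such that $c+r$ is a $3\cdot2^{-w/4}$-index string.
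\end{lemma}

\begin{proof}
Put $k=\lceil12(\log n)/w\rceil$ and $L=\lfloor k2^{w/4}\rfloor$. Let $\mathcal R$ be the support of a $2^{-wk}$-biased multiset in $\F_2^{wn}$. Since $2^{wk}\le2^wn^{12}$, it can be listed in polynomial time. Fix $c$ and draw $r$ from the multiset.

Consider $k$ pairs $(a_i,b_i)$ that increase strictly in both coordinates and have $a_i\ne b_i$. We claim that they are the edges of a forest. Each position has at most one outgoing edge $a_i\to b_i$ and at most one incoming edge, so any cycle is directed. On a directed cycle, $a_i\mapsto b_i$ would be an increasing bijection of a finite set. It would then be the identity, which is excluded.

The conditions $r[a_i]+r[b_i]=c[a_i]+c[b_i]$ are therefore $wk$ independent affine equations. So the given pairs form a self-matching of $c+r$ with probability at most $2\cdot2^{-wk}$.

Cut $[n]$ into $\lceil n/L\rceil$ blocks of length at most $L$. For two given blocks, possibly equal, the probability that some self-matching has $k$ pairs going from the first to the second is at most
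\[
2\binom Lk^2 2^{-wk}\le2\left(e^22^{-w/2}\right)^k\le2\cdot2^{-wk/4}\le 2n^{-3}.
\]
Here we used $e^2\le2^{w/4}$. There are at most $n^2$ pairs of blocks, so for some $r$ none of these events occurs. A self-matching joins a chain of pairs of blocks. Hence $\SM(c+r)\le2\lceil n/L\rceil k$, which is at most $3\cdot2^{-w/4}n$ for large $n$.
\end{proof}

A suitable $r$ can be found in polynomial time by computing $\SM(c+r)$ for each candidate. Its index in $\mathcal R$, which we call the \emph{seed}, has $O(\log n)$ bits.

\subsection{Algebraic Geometry Codes of Every Length}

Each layer must lose a vanishing number of bits as its width grows, so we use algebraic geometry codes. Our layers have different fields but a common length. We therefore record a version of these codes that holds for every length.

We use the following facts about the tower $F_1\subset F_2\subset\cdots$ of Garcia and Stichtenoth \cite{GS} over $\F_{s^2}$, where $s$ is a power of $2$.
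\begin{itemize}
\item $F_m$ has genus at most $s^m$. It has a rational place $P_\infty$ that is totally ramified over $F_1$, and a set of $N=s^m(s-1)$ other rational places, which lie above places of $F_1$ that split completely.
\item For $m\ge2$, the extension $F_m/F_{m-1}$ is Galois of degree $s$. Its group fixes $P_\infty$ and acts freely on these $N$ places, by translating their last coordinate.
\item For $a<N$, a generator matrix for the evaluations of the Riemann--Roch space $L(aP_\infty)$ at the $N$ places can be computed in polynomial time \cite{SAKSD}.
\item The restriction of this code to any $n'$ of the places can be decoded in polynomial time from fewer than $n'-a-s^m$ half-errors. This is the basic decoding algorithm \cite{SV}, applied to the unerased places.
\end{itemize}

\begin{lemma}\label{lem:AG}
Fix an even integer $w\ge4$. For all sufficiently large $n$ and all integers $0\le t\le n$, there is a linear code of length $n$ over $\F_{2^w}$, of dimension at least $n-t-7\cdot2^{-w/2}n$, that can be constructed, encoded, and decoded from $t$ half-errors in polynomial time.
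\end{lemma}

\begin{proof}
We pass to an intermediate field of the tower, as in \cite{Bal}. Let $s=2^{w/2}$, and let $m\ge2$ be minimal with $N=s^m(s-1)\ge n$. Let $h$ be the largest power of $2$ with $N/h\ge n$. Then $h<s$ and $N/h<2n$. Put $G=s^m/h$, so that $G<2n/(s-1)\le3n/s$.

Choose a subgroup $H$ of $\mathrm{Gal}(F_m/F_{m-1})$ of order $h$, and choose $n$ of its orbits on the $N$ places. Put $a=n-t-G-1$. If $a<0$, the zero code satisfies the lemma. Otherwise, take the $H$-invariant functions in $L(haP_\infty)$, and evaluate them once on each chosen orbit. These functions can be found by linear algebra, since they are exactly those whose evaluations are constant on all orbits. The evaluation map is injective because $ha<hn$.

By the Hurwitz formula, the fixed field of $H$ has genus at most $G+1$. By the Riemann--Roch theorem in that field, the dimension is at least
\[
a+1-(G+1)=n-t-2G-1\ge n-t-7n/s .
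\]
To decode, repeat each received symbol $h$ times. This gives at most $ht$ half-errors on $hn$ places, and $ht<h(t+1)=hn-ha-s^m$.
\end{proof}

\subsection{The Layered Code}\label{sec:layers}

\paragraph{Layer $0$.} Put $\lambda=\log(4/\eta)\ge2$ and $\eps_0=\eta/(20\lambda^2)$. We have $2\log(1/\eps_0)+5\le2\lambda+4\log\lambda+10\le10\lambda$, and so
\begin{equation}\label{eq:phi0}
\varphi(\eps_0)\le\frac{\eta}{2\lambda}\le\frac\eta4 .
\end{equation}
Let $X_0$ be the $\eps_0$-index string of Theorem~\ref{thm:base}. Its alphabet size $W$ satisfies
\begin{equation}\label{eq:W}
W=O\left(\eta^{-12/7}\lambda^{24/7}\right)=O\left(\eta^{-7/4}\right).
\end{equation}

\paragraph{Widths.} Let $B$ be the largest even integer with $W2^B\le q$. Since $q\ge C\eta^{-4}$, taking $C$ large ensures that $2^B\ge16\eta^{-9/4}$. Put $w=2\lceil8\lambda\rceil$, so that $32\le16\lambda\le w\le17\lambda$. We split $B$ into even widths $w_1,\dots,w_k$.

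If $B<2w$, take $k=1$ and $w_1=B$. Otherwise choose $k\ge2$ with $2^{k-1}w\le B<2^kw$, and take
\[
w_1=w,\qquad w_j=2^{j-2}w\quad(2\le j<k),\qquad w_k=B-2^{k-2}w .
\]
In both cases the widths sum to $B$, and they have the following properties:
\begin{equation}\label{eq:widths}
2^{w_j}\ge\eta^{-9/4}\ \text{ for all }j,\qquad
w_j\le3w\ \text{ for }j\le2,\qquad
2w_{j-1}\le w_j\le6w_{j-1}\ \text{ for }j\ge3 .
\end{equation}

\paragraph{Guides.} Each layer $j\ge1$ is aligned using an earlier layer, called its \emph{guide}, which will be a $\theta_j$-index string. For $j\le2$, the guide is layer $0$ and $\theta_j=\eps_0$. For $j\ge3$, the guide is layer $j-1$ and $\theta_j=3\cdot2^{-w_{j-1}/4}$. In the latter case write $v=w_{j-1}$. Since $v\ge16\lambda\ge32$, we have $2^{-v/8}\le\eta/16$ and $v2^{-v/8}\le2$. Therefore
\begin{equation}\label{eq:phij}
\varphi(\theta_j)\le3v2^{-v/4}\le\frac\eta5\,v2^{-v/8}<\frac\eta2 .
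\end{equation}

\paragraph{Codes.} Put $t_j=\lfloor(\delta+\varphi(\theta_j))n\rfloor$, which is at most $n$ by \eqref{eq:phi0} and \eqref{eq:phij}. Let $\mathcal C_j$ be the code of Lemma~\ref{lem:AG} over $\F_{2^{w_j}}$ that corrects $t_j$ half-errors. Then
\begin{equation}\label{eq:dim}
\dim\mathcal C_j\ge\left(\eta-\varphi(\theta_j)-7\cdot2^{-w_j/2}\right)n .
\end{equation}
If $k\ge2$, this gives $\dim\mathcal C_1\ge\eta n/2$. For large $n$, the message of $\mathcal C_1$ thus has room for $k-1$ seeds.

\begin{algo}[Encoding]\label{alg:enc}
The input is a message, split into parts $m_1,\dots,m_k$.
\begin{enumerate}
\item For $j=2,\dots,k$, encode $m_j$ as $c_j\in\mathcal C_j$. Use Lemma~\ref{lem:mask} to find a mask $r_j$ such that $X_j=c_j+r_j$ is a $3\cdot2^{-w_j/4}$-index string.
\item Encode $m_1$ together with the seeds of $r_2,\dots,r_k$ as $c_1\in\mathcal C_1$. Put $r_1=0$ and $X_1=c_1$.
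\item Output the string whose $a$-th symbol is $(X_0[a],X_1[a],\dots,X_k[a])$.
\end{enumerate}
\end{algo}

The output uses at most $W2^B\le q$ letters. Any other letter in a received word must have been inserted, and the decoder replaces it by a fixed valid letter.

\begin{algo}[Decoding]\label{alg:dec}
The input is a received word $Y$. For $j=1,\dots,k$, do the following.
\begin{enumerate}
\item Let $S$ be the guide of layer $j$, which is already known. Let $Y_j$ be the restriction of $Y$ to the guide layer and layer $j$.
\item Apply Lemma~\ref{lem:index} to $S$ and $Y_j$ with $\eps=\theta_j$. Subtract $r_j$ from each resulting word and run the decoder of $\mathcal C_j$ on it.
\item Among the codewords $c\in\mathcal C_j$ obtained, select one with $\ED(Y_j,(S,c+r_j))\le\delta n$. Put $X_j=c+r_j$ and read $m_j$ from $c$. If $j=1$, also read the seeds, which determine $r_2,\dots,r_k$.
\end{enumerate}
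Output $m_1,\dots,m_k$.
\end{algo}

\begin{lemma}\label{lem:correct}
If $Y$ is within edit distance $\delta n$ of the output of Algorithm~\ref{alg:enc}, then Algorithm~\ref{alg:dec} returns the message.
\end{lemma}

\begin{proof}
Suppose that all layers before $j$ have been recovered. Then the decoder knows $r_j$ and the guide $S$, and $S$ is a $\theta_j$-index string. Restricting to two layers does not increase edit distance, so $\ED(Y_j,(S,X_j))\le\delta n$. By Lemma~\ref{lem:index}, one of the words in Step 2 is within $t_j$ half-errors of $X_j$. Thus $c_j$ is among the codewords obtained, and it passes the test in Step 3.

It remains to show that no other $c\in\mathcal C_j$ passes. Consider a common subsequence of $(S,c_j+r_j)$ and $(S,c+r_j)$. At most $n-t_j-1$ of its pairs match a position to itself, because $\mathcal C_j$ has Hamming distance at least $t_j+1$. The remaining pairs form a self-matching of $S$, so there are at most $\theta_jn$ of them. As $t_j+1>(\delta+\theta_j)n$, the subsequence has length less than $(1-\delta)n$. The two strings are therefore at edit distance more than $2\delta n$. By the triangle inequality, $c$ fails the test.
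\end{proof}

\begin{lemma}\label{lem:rate}
For all sufficiently large $n$, the message has at least $\eta n(B-O(1))$ bits.
\end{lemma}

\begin{proof}
By \eqref{eq:dim}, the codes $\mathcal C_1,\dots,\mathcal C_k$ together hold at least
\[
n\Bigl(\eta B-\sum_jw_j\varphi(\theta_j)-7\sum_jw_j2^{-w_j/2}\Bigr)
\]
bits. We show that both sums are $O(\eta)$, regardless of the number of layers.

In the first sum, each term with $j\le2$ is at most $3w\cdot\eta/(2\lambda)\le26\eta$, by \eqref{eq:phi0} and \eqref{eq:widths}. The widths $w_2,w_3,\dots$ are distinct integers. So by \eqref{eq:widths} and \eqref{eq:phij}, the terms with $j\ge3$ total at most
\[
\frac{6\eta}5\sum_{v\ge1}v^22^{-v/8}=O(\eta).
\]
In the second sum, \eqref{eq:widths} gives $2^{-w_j/2}=2^{-4w_j/9}\,2^{-w_j/18}\le\eta\,2^{-w_j/18}$. No width occurs more than twice, so this sum is at most $2\eta\sum_{v\ge1}v2^{-v/18}=O(\eta)$.

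Finally, for fixed $\delta$ and $q$ the seeds occupy $O(\log n)$ bits, which is less than $\eta n$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both algorithms are deterministic and run in polynomial time, and Lemma~\ref{lem:correct} shows that decoding succeeds. Since $B>\log q-\log W-2$, Lemma~\ref{lem:rate} bounds the gap by $\eta(\log W+O(1))$. By \eqref{eq:W}, this is at most $\eta\left(\frac74\log\frac1\eta+O(1)\right)$.
\end{proof}

\section{Lower Bounds on the Gap and Comparison with the GV Bound}\label{sec:lower}

The following bounds come from the argument of \cite{HSS}, in which the adversary deletes the rarest letters. We include the short proof so that the constants can be compared.

\begin{theorem}[after \cite{HSS}]\label{thm:lower}
For fixed $\delta$ and $q\ge2$, every code of length $n$ over $q$ letters that corrects $\delta n$ deletions has gap at least
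\[
\max\left\{\eta\log\frac1{\eta+1/q},\ \frac{\min\{\delta,\eta\}}4\right\}-o(1).
\]
\end{theorem}

\begin{proof}
Distinct codewords have no common subsequence of length $\eta n$. We ignore the rounding of lengths, which affects only the $o(1)$ term.

In any codeword, the $\lceil\eta q\rceil$ most frequent letters occupy at least $\eta n$ positions. Keeping $\eta n$ of these positions leaves one of at most $2^q\lceil\eta q\rceil^{\eta n}$ strings. This proves the first bound.

For the second, put $\beta=\min\{\delta,\eta\}$. Among the first $\beta n$ symbols, keep $\beta n/2$ that use only the $\lceil q/2\rceil\le2q/3$ letters most frequent there. Also keep $(\eta-\beta/2)n$ of the remaining $(1-\beta)n\ge\eta n$ symbols. The result is one of at most $2^q(2/3)^{\beta n/2}q^{\eta n}$ strings, and $\frac12\log\frac32>\frac14$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alphabet}]
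The gap in Theorem~\ref{thm:main} is at most $C+2$, because $\eta\log(1/\eta)\le1$. Since $\eta>\eps$, we also have $\eta^{-4}\le2^{4/\eps}$. So some $q=2^{O(1/\eps)}$ satisfies both $q\ge C\eta^{-4}$ and $(C+2)/\log q\le\eps$, which gives the codes. Conversely, a family of rate at least $1-\delta-\eps$ has gap at most $\eps\log q$. Theorem~\ref{thm:lower} then gives $\log q\ge\min\{\delta,\eta\}/(4\eps)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GV}]
We may assume that $C\ge4$, so that $q\ge4/\eta$. We have $H_q(\delta)\log q=\delta\log(q-1)+H_2(\delta)$. Hence the gap of the bound \eqref{eq:GV} is
\[
2H_2(\delta)-2\delta\log\frac q{q-1}\ \ge\ 2\eta\log\frac1\eta-\frac3{q-1}\ \ge\ \eta\left(2\log\frac1\eta-1\right).
\]
This exceeds $\eta\left(\frac74\log\frac1\eta+C\right)$ whenever $\eta<2^{-4(C+1)}$. Take $\delta_0=1-2^{-4(C+1)}$.
\end{proof}

For small $\eta$ and $q\ge C\eta^{-4}$, the optimal gap thus lies between $1-o(1)$ and $\frac74+o(1)$ times $\eta\log(1/\eta)$. The construction uses layer $0$ only through its alphabet size, so any better index string lowers the coefficient. By the twins theorem \cite{BZ}, a long $\eps$-index string needs $\Omega(\eps^{-3/2})$ letters, so a fixed index string in layer $0$ cannot take the coefficient below $3/2$. We leave open whether some other code can.

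\end{document}
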